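\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bw}{\bar w}

\begin{document}

\title[Nonlinear metastability of bar states]{Nonlinear metastability and the time of relaxation to bar states for the 2D Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Beck and Wayne proved decay at the rate $\sqrt\nu$ for an approximate linearization of the Navier-Stokes equations about a bar state. We study the nonlinear equations, for perturbations of the vorticity that are small in $L^2$ independently of the viscosity $\nu$. On the square torus we show that the non-shear part of the solution, apart from the neutral modes, relaxes in time average on the time scale $\nu^{-1/2}+d/\nu$. Here $d$ measures the distance of the data from the bar states, and the time scale is optimal for all small $\nu$ and $d$. On rectangular tori we prove exponential decay at the rate $\sqrt\nu$ for $L^2$ perturbations of size $c\nu^{1/2}$. The best previous size was $\nu^{2/3+}$.
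\end{abstract}

\maketitle

\section{Introduction}

Freely decaying two-dimensional flows at high Reynolds number organize quickly into coherent patterns, which persist until viscosity removes them. On the torus these patterns are dipoles and the unidirectional flows called bar states, or Kolmogorov flows \cite{YMC}. Beck and Wayne \cite{BW} explained the separation of time scales by the interaction of shear and diffusion. They linearized about a bar state on the square torus, discarded a nonlocal term, and proved that the non-shear modes decay like $e^{-M\sqrt\nu t}$ for $t\le\tau/\nu$. They left open the full linearization, which has since been settled, and the nonlinear problem, which is our subject.

Consider the vorticity equation
\begin{equation}\label{NS}
\partial_t\omega+\nabla^\perp\Delta^{-1}\omega\cdot\nabla\omega=\nu\Delta\omega,\qquad \nabla^\perp=(-\partial_y,\partial_x),
\end{equation}
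for $\omega$ of mean zero, with period $2\pi$ in $x$ and $2\pi/\kappa$ in $y$, where $\kappa\ge1$. The bar state is $e^{-\nu t}\cos x$. We normalize the area to be one and write $\|\cdot\|$ for the $L^2$ norm. The Fourier modes are $e^{i(kx+\ell y)}$ with $(k,\ell)\in\mathbb Z\times\kappa\mathbb Z$. We write $f_0$ for the average of $f$ in $y$, and $f_{\ne}=f-f_0$. Let $P$ be the projection onto the modes with $k^2+\ell^2=1$, and set
\[
\Omega=P\omega,\qquad w=\omega-\Omega .
\]
After a translation and a rescaling, data near a bar state have the form
\begin{equation}\label{data}
\omega(0)=\cos x+b\cos y+w(0),\qquad \eps:=\|w(0)\|,
\end{equation}
with $b\ge0$, and $b=0$ if $\kappa>1$. Shear flows and elements of the range of $P$ decay only through the heat equation. The part of the solution that should decay rapidly is therefore $w_{\ne}$.

Our first result concerns the square torus. Put $d=b+\eps^{4/5}$ and $T_*=\nu^{-1/2}+d/\nu$. Theorem \ref{T1} states that if $d$ is below a constant \emph{independent of $\nu$}, then
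\[
\frac1T\int_0^T\|w_{\ne}\|^2\,dt\le C\Big(\frac{T_*}{T}\Big)^{5/7}\eps^2,\qquad 0<T\le\tau/\nu .
\]
Theorem \ref{T3} shows that $T_*$ cannot be replaced by anything smaller. So the linear time scale $\nu^{-1/2}$ survives exactly up to $d\sim\sqrt\nu$, and relaxation is faster than viscous decay whenever $d\ll1$. For $\kappa>1$, Theorem \ref{T2} gives exponential decay at the rate $\sqrt\nu$, pointwise in time, when $\eps\le c\sqrt\nu$. It also gives relaxation in time average on the scale $\nu^{-1/2}+\eps/\nu$ for all $\eps\le c$.

Much is known about the linear problem. The rate $\sqrt\nu$ for the full linearization was proved by Ibrahim, Maekawa and Masmoudi \cite{IMM} for a steady amplitude, and by Wei, Zhang and Zhao \cite{WZZ} and Wei and Zhang \cite{WZ} for the decaying one. For the nonlinear problem with $\kappa>1$, Lin and Xu \cite{LX} treated $L^2$ perturbations of size $O(\nu)$, and \cite{WZZ} reached $\nu^{\gamma}$ for any $\gamma>2/3$. Chen, Jia, Wei and Zhang \cite{CJWZ} obtained $\nu^{1/3}$ for perturbations in $H^3$. For Poiseuille flow, N.~Zhang \cite{Zh} recently obtained $\nu^{5/8}$ with one streamwise derivative. The exponent $1/2$ of Theorem \ref{T2} is the one known to be optimal for rough perturbations of Couette flow \cite{MZ,LMZ}.

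The nonlinear problem on the square torus is singled out as open in \cite{WZZ,CEW}. The only positive result we know of is in \cite{LX}: for perturbations of size $O(\nu)$, $w_{\ne}$ becomes small at some time before $\tau/\nu$. Coti Zelati, Elgindi and Widmayer \cite{CEW} found data arbitrarily close to the bar state for which $\|w_{\ne}(t)\|\gtrsim\|w_{\ne}(0)\|$ at times of order $1/\nu$. Thus the linear estimate has no literal nonlinear counterpart when $\kappa=1$, and $\eps$ cannot be replaced by $\|w_{\ne}(0)\|$ in Theorem \ref{T1}.

As in \cite{CKRZ,LX}, we control high frequencies by an exact dissipation law and low frequencies by the inviscid dynamics. For the latter we use a space-time estimate derived from resolvent bounds, in the spirit of \cite{IMM,LWZ,CJWZ}. We place the cutoff between the two ranges according to the size of the data as well as the viscosity. This is possible because the nonlinearity does not contribute to the dissipation law, and it is what frees the size of the data from $\nu$. Three further tools adapt known ideas. The amplitude of the $y$-bar mode is controlled by a Casimir, as in the inviscid works \cite{WS,El}, though ours is truncated rather than polynomial. The functional in Lemma \ref{flux} is a variant of finite-amplitude wave activity \cite{MS}. Lemma \ref{mor} is a discrete Morawetz estimate \cite{Mo}, and a related positive commutator is used in \cite{Zh}.

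In \S\ref{S2} we control the anomalous modes. The square torus is treated in \S\ref{S3}, rectangular tori in \S\ref{S4}, and lower bounds in \S\ref{S5}. In \S\ref{S6} we list what we have not proved. Throughout, $\tau>0$ is fixed, $0\le t\le\tau/\nu$, and $c,C$ denote positive constants depending only on $\tau$ and $\kappa$. By continuous dependence in $L^2$ we may assume that the data are smooth.

\section{Anomalous modes}\label{S2}

Let $\Lambda=1+\Delta^{-1}$, with $\Delta^{-1}1=0$. For fixed $\ell$ we write $n_k=k^2+\ell^2$ and $\lambda_k=1-1/n_k$. The kernel of $\Lambda$ is the range of $P$, and $c\le\Lambda\le1$ on its orthogonal complement. With $\{f,g\}=f_xg_y-f_yg_x$, $h=\Lambda w$ and $u=(u^x,u^y)=\nabla^\perp\Delta^{-1}w$, equation \eqref{NS} reads
\begin{equation}\label{NS2}
\partial_t\omega-\nu\Delta\omega=\{\omega,h\}=\{\Omega,h\}-\nabla\cdot(uw).
\end{equation}
The first lemma is the energy-enstrophy balance used in \cite{LX}.

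\begin{Lemma}\label{energy}
We have
\[
\|w(t)\|^2+\nu\int_0^t\|\nabla w\|^2\le C\eps^2,\qquad
\big|e^{2\nu t}\|\Omega(t)\|^2-\|\Omega(0)\|^2\big|\le C\eps^2 .
\]
\end{Lemma}

\begin{proof}
Pairing \eqref{NS2} with $h$ gives $\frac{d}{dt}\langle\Lambda w,w\rangle=-2\nu\langle\Lambda\nabla w,\nabla w\rangle$, hence the first bound. Pairing it with $\omega$ gives $\frac{d}{dt}(e^{2\nu t}\|\omega\|^2)=-2\nu e^{2\nu t}(\|\nabla w\|^2-\|w\|^2)$, hence the second.
\end{proof}

When $\kappa=1$ this does not prevent a transfer between the $x$-bar and $y$-bar modes. Write $e^{\nu t}\Omega=A\cos(x-x_0)+B\cos(y-y_0)$ with $A,B\ge0$.

\begin{Proposition}\label{amp}
Let $\kappa=1$ and $T\le\tau/\nu$. There is a constant $K$, depending only on $\tau$, such that if $d=b+\eps^{4/5}$ is positive and small enough, then on $[0,T]$
\[
B\le\rho:=K\big(d+d^{5/7}(\nu T)^{2/7}\big),\qquad |A-1|\le C\rho^2 .
\]
\end{Proposition}

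\begin{proof}
We take $K\ge4$ large and then $d$ so small that $\rho$ is small. Constants below do not depend on $K$. Note that
\begin{equation}\label{rhoK}
b\le\rho/4,\qquad \eps\le(\rho/K)^{5/4},\qquad \eps\sqrt{\nu T}\le(\rho/K)^{7/4}.
\end{equation}
By Lemma \ref{energy}, $A^2+B^2=1+b^2+O(\eps^2)$, so $|A-1|\le C\rho^2$ as long as $B\le\rho$. Suppose that $B$ first reaches $\rho$ at a time $t_1\le T$. Let a tilde denote multiplication by $e^{\nu t}$, and put $m=(\tilde\omega-1-b)_+$. Then $\|m(0)\|\le\eps$. For $t\le t_1$ the function $(\tilde\Omega-1-b)_+$ is at most $2\rho$ and is supported where $|x-x_0|\le C\sqrt\rho$. At time $t_1$ it exceeds $\rho/2$ on a set of measure $c\sqrt\rho$. Hence, for $K$ large,
\[
\|m(t)\|\le C\rho^{5/4}\quad(t\le t_1),\qquad \|m(t_1)\|\ge c\rho^{5/4}.
\]

Where $m>0$ we have $A(1-\cos(x-x_0))\le2\rho+|\tilde w|$, and therefore $|\nabla\tilde\Omega|^2\le C(\rho+|\tilde w|)$. The part of this set on which $|\tilde w|\le\rho$ has measure at most $C\sqrt\rho$. On the remaining part, $|\nabla\tilde\Omega|^2\le C\tilde w^2/\rho$. Thus
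\[
\int_{m>0}|\nabla\tilde\Omega|^2\le C(\rho^{3/2}+\eps^2/\rho)\le C\rho^{3/2}.
\]
Since $\tilde\omega$ is transported by a divergence-free field with source $\nu(\Delta+1)\tilde w$,
\[
\frac12\frac{d}{dt}\|m\|^2=-\nu\int_{m>0}(\nabla\tilde\Omega+\nabla\tilde w)\cdot\nabla\tilde w+\nu\int m\tilde w
\le C\nu\big(\rho^{3/4}\|\nabla w\|+\rho^{5/4}\eps\big).
\]
Integrating and using Lemma \ref{energy} and \eqref{rhoK}, we get
\[
c\rho^{5/2}\le\eps^2+C\rho^{3/4}\eps\sqrt{\nu T}+C\rho^{5/4}\eps\le CK^{-5/4}\rho^{5/2}.
\]
This is false for $K$ large.
\end{proof}

\section{Rapid decay on the square torus}\label{S3}

\begin{Theorem}\label{T1}
Let $\kappa=1$ and $\tau>0$. There are $c,C>0$ such that if $0<\nu\le c$ and the data \eqref{data} satisfy $d=b+\eps^{4/5}\le c$, then for all $0<T\le\tau/\nu$
\[
\frac1T\int_0^T\|w_{\ne}(t)\|^2\,dt\le C\Big(\frac{T_*}{T}\Big)^{5/7}\eps^2,\qquad T_*=\frac1{\sqrt\nu}+\frac d\nu .
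\]
\end{Theorem}

In particular, $T_*$ is of order $\nu^{-1/2}$ for all perturbations of $L^2$ norm at most $\nu^{5/8}$.

We begin with two estimates that hold for every $\kappa\ge1$. Given an integer $N\ge1$, define
\[
\|f\|_X^2=\sum_{\ell\ne0}\sum_k\Big(1+\frac{N|\ell|}{n_k}\Big)|\hat f(k,\ell)|^2\ \ge\ \|f_{\ne}\|^2 .
\]
For a time interval $I$, let $\|\cdot\|_I$ be the norm of $L^2(I;L^2)$ and let $\iint$ be the corresponding space-time integral. Suprema are taken over $t\in I$. We write $\|\cdot\|_{\infty,2}$ for the norm of $L^\infty_xL^2_y$. The Sobolev inequality in $y$ gives
\begin{equation}\label{tri}
\Big|\int gf_1f_2\Big|\le\|g\|_{L^2_xL^\infty_y}\|f_1\|_{\infty,2}\|f_2\|,\qquad \|g\|_{L^2_xL^\infty_y}\le C(\|g\|+\|g_y\|).
\end{equation}

\begin{Lemma}\label{vel}
If $f$ has mean zero and $u=\nabla^\perp\Delta^{-1}f$, then
\begin{gather*}
\|u_0\|_{L^\infty}\le C\|f\|,\qquad \|u_{\ne}\|_{\infty,2}\le C\|f_{\ne}\|,\qquad \|u^x\|_{\infty,2}\le CN^{-1/2}\|f\|_X,\\
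\|u^y_{\ne}f\|+\|(u^yf)_{\ne}\|\le C\|f\|\big(\|f\|_X+N^{-1}\|\nabla f\|\big).
\end{gather*}
\end{Lemma}

\begin{proof}
The first three bounds follow from Cauchy-Schwarz in $k$, using $\sum_k|\ell|/n_k\le C$. For the last, it suffices by the first to estimate $u^y_{\ne}f$. The part of $u_{\ne}$ with $|k|,|\ell|\le N$ is bounded in $L^\infty$ by
\[
\|f\|_X\Big(\sum_{0<|\ell|\le N}\sum_k\frac1{k^2+N|\ell|}\Big)^{1/2}\le C\|f\|_X .
\]
By Ladyzhenskaya's inequality, the rest has $L^4$ norm at most $CN^{-1/2}\|f_{\ne}\|$, and $\|f\|_{L^4}^2\le C\|f\|\|\nabla f\|$.
\end{proof}

The linearized Euler operator and its transport part are
\[
\cL=\partial_t+\sin x\,\partial_y\Lambda,\qquad \cD=\partial_t+\sin x\,\partial_y .
\]

\begin{Proposition}\label{dual}
Let $f$ be a smooth real function on a compact time interval $I$, with $Pf_{\ne}=0$. There is a real function $\varphi$, of class $H^1$ in time and containing only modes with $|k|\le2N$, $0<|\ell|\le N$ and $n_k>1$, such that
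\begin{equation}\label{dual1}
\|f\|_{L^2(I;X)}\le\Big|\iint\varphi\,\cL f\Big|+CN\sup\|f\|+CN^{-1}\|\nabla f\|_I
\end{equation}
and
\begin{equation}\label{dual2}
\|\varphi_y\|_I\le CN^2,\quad \|\cD\varphi\|_I\le CN^{1/2},\quad
\|\cos x\,\varphi_y\|_I+\|\partial_x\cD\varphi\|_I+\sup\|\varphi\|\le CN .
\end{equation}
\end{Proposition}

Since $\varphi_0=0$, we also have $\|\varphi\|_I\le CN^2$ and $\|\cos x\,\varphi\|_I\le CN$. We first deduce Theorem \ref{T1} and then prove the proposition.

\subsection{The moving frame}
We may assume $\eps>0$. Let $\rho$ be as in Proposition \ref{amp}, and let $\delta$ be a small constant to be fixed below. Put $N=\lfloor(\sqrt\nu+\rho/\delta)^{-1/2}\rfloor$, which is at least $1$ when $\nu$ and $d$ are small. Then
\begin{equation}\label{small}
\nu\le N^{-4},\qquad \rho\le\delta N^{-2},\qquad \eps\le\delta N^{-5/2}.
\end{equation}
Write $\Omega=\alpha(t)[\cos(x-x_0(t))+\beta(t,y)]$, so that $c\le\alpha\le C$ and $|\beta|+|\beta_y|\le C\rho$.

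Pair \eqref{NS2} with $e=e^{\pm ix}$ or $e^{\pm iy}$. The first term on the right gives $\int\{e,\Omega\}h$, which involves only the modes $(\pm1,\pm1)$ of $w$. It is $O(\rho\|w_{\ne}\|)$ for $e=e^{\pm ix}$ and $O(N^{-1/2}\|w\|_X)$ for $e=e^{\pm iy}$. The second term is $O(\eps\|w_{\ne}\|)$, since it vanishes when both factors are shear flows. Therefore
\begin{equation}\label{mod}
|\dot\alpha+\nu\alpha|+|\dot x_0|\le C\delta N^{-2}\|w\|_X,\qquad |\beta_t|\le CN^{-1/2}\|w\|_X .
\end{equation}
Now translate $x$ by $x_0(t)$ and use $\int_0^t\alpha$ as the new time, still called $t$. Let $I$ be the image of $[0,T]$. All our bounds change only by constant factors, and, modulo $\ker\Lambda$,
\begin{equation}\label{weq}
\cL w=F-\beta_yh_x,\qquad F=\alpha^{-1}\big[\nu\Delta w+\dot x_0w_x-\nabla\cdot(uw)\big].
\end{equation}
Set $\cX=\|w\|_{L^2(I;X)}$ and $\cR=N\eps+N^{-1}\|\nabla w\|_I$, and let $\varphi$ be given by Proposition \ref{dual} for $f=w$. We show that both terms of \eqref{weq}, tested against $\varphi$, are at most $C(\cR+\delta\cX)$.

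\subsection{The term $F$}
If $g$ contains only modes with $|k|\le3N$, then
\begin{equation}\label{Fest}
\Big|\iint gF\Big|\le CN^{-2}(\|g\|_I+\|g_y\|_I)(\cR+\delta\cX).
\end{equation}
To see this, normalize $\|g\|_I+\|g_y\|_I=1$ and integrate by parts once. By \eqref{mod}, \eqref{tri} and Lemma \ref{vel}, the terms $\nu\Delta w$, $\dot x_0w_x$, $\partial_x(u^xw)$ and $\partial_y(u^yw)$ contribute at most $C$ times
\[
\nu N\|\nabla w\|_I,\qquad N\eps\,\delta N^{-2}\cX,\qquad N\eps N^{-1/2}\cX,\qquad \eps(\cX+\cR)
\]
respectively. Now use \eqref{small}. Taking $g=\varphi$ gives the required bound.

\subsection{The term $\beta_yh_x$}
This term is too large to estimate directly, but it oscillates in time near the extrema of the shear. With $\psi=\beta\sin x\,\varphi$ we have
\[
\beta_y\varphi=\beta_y\cos^2x\,\varphi-\beta\sin x\,\cD\varphi-\beta_t\sin x\,\varphi+\cD\psi .
\]
Paired with $h_x$, the first two terms give at most $C\rho N\|\nabla w\|_I\le C\cR$. In the third we move $\partial_x$ onto $\sin x\,\varphi$ and obtain $CN^{-1/2}\cX\cdot N^3\eps\le C\delta\cX$.

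For the fourth, note that $\|\psi\|_I+\|\psi_y\|_I\le C\delta$, that $\sup\|\psi\|\le C/N$, and that an $x$-derivative of $\psi$ costs a factor $CN$. Integration by parts and \eqref{weq} give
\begin{gather*}
\iint\cD\psi\,h_x=-\Big[\int\psi_xh\Big]_{\partial I}-\iint\cos x\,\psi_yh_{\ne}+\iint\psi_x\cD h,\\
\cD h=\Lambda F-\Lambda(\beta_yh_x)-\Delta^{-1}(\sin x\,h_y).
\end{gather*}
The first two terms on the right of the first line are at most $C\eps+C\delta\cX$. The three parts of $\cD h$ contribute at most $CN^{-1}(\cR+\delta\cX)$ by \eqref{Fest}, $CN\rho\|\nabla w\|_I\le C\cR$, and $C\|\psi\|_I\|w_{\ne}\|_I\le C\delta\cX$.

\subsection{Estimate of the time average}
By \eqref{dual1}, $\cX\le C\cR+C\delta\cX$. Fix $\delta$ so that the last term is absorbed. Lemma \ref{energy} and \eqref{small} then give
\[
\int_0^T\|w_{\ne}\|^2\le C\eps^2\Big(N^2+\frac1{\nu N^2}\Big)\le C\eps^2\,\frac{\sqrt\nu+\rho}{\nu}\le C\eps^2\big(T_*+T_*^{5/7}T^{2/7}\big).
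\]
This proves Theorem \ref{T1} for $T\ge T_*$. For $T\le T_*$ it follows from Lemma \ref{energy}. \qed

\subsection{Proof of Proposition \ref{dual}}
We need a Green's function for a three-term recurrence.

\begin{Lemma}\label{green}
Let $\ell\ne0$, $z\in\mathbb R$, $|j|\le N$ and $n_j>1$. There is a sequence $(G_k)_{|k|\le2N+1}$, measurable in $z$ and vanishing where $n_k=1$, such that
\[
\tfrac12\lambda_k(G_{k+1}+G_{k-1})-zG_k=\delta_{kj},\qquad |G_{k+1}-G_{k-1}|\le C\qquad(|k|\le2N),
\]
and $|G_k|\le C\sqrt{n_k}$ for all $k$.
\end{Lemma}

\begin{proof}
By reflection in $k$ and the substitution $G_k\to\pm(-1)^kG_k$, we may assume $j\ge0$ and $z\ge0$. If $|\ell|=1$ we set $G_k=0$ for $k\le0$ and consider only the equations with $k\ge1$. For $H=-\lambda_jG/2$ the equations are
\[
-H_{k+1}+2H_k-H_{k-1}+q_kH_k=\delta_{kj},\qquad q_k=2z/\lambda_k-2 .
\]
Let $E$ be the interval of those $k$ under consideration for which $z\ge1-1/(4n_k)$. On $E$ we have $q_k\ge1/n_k$.

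Suppose $j\in E$. Solve the equations on $E$ with zero values at the two neighbouring points. By the maximum principle $H\ge0$. Summing the equations over $E$, and over initial segments of $E$, gives $\sum_EH_k/n_k\le1$ and $|H_{k+1}-H_k|\le1$. If $H_k\ge2\sqrt{n_k}$, then $H_i\ge H_k/2$ and $n_i\le4n_k$ for $|i-k|\le\sqrt{n_k}$. It follows that $H_k\le8\sqrt{n_k}$ on $E$. Let $m$ be the right neighbour of $E$. If $m\le2N$, the equation at $m$ gives $H_{m+1}=-H_{m-1}$. If instead $j\notin E$, put $m=j$, $H_k=0$ for $k\le m$, and $H_{m+1}=-1$.

In both cases it remains to continue $H$ to the right of a point $m\notin E$, $0\le m\le2N$, with $H_m=0$ and $|H_{m+1}|\le1$. The continuation to the left of $E$, where it is needed, is symmetric. Since $m\notin E$, we have $z=\cos\theta$ with $0<\theta\le\pi/2$ and $\sin^2\theta\ge1/(4n_m)$. With $U_p=\sin p\theta/\sin\theta$,
\[
H_k=H_{m+1}U_{k-m}+\sum_{m<i<k}\frac{2z}{n_i-1}H_iU_{k-i}.
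\]
Here $|U_p|\le2\sqrt{n_m}$, $|U_{p+1}-U_p|\le\sqrt2$, and $\sum_{i>m}(n_i-1)^{-1}\le C/\sqrt{n_m}$. Gronwall's inequality gives $|H_k|\le C\sqrt{n_m}$, and then $|H_{k+1}-H_k|\le C$.
\end{proof}

Extend $f$ by zero outside $I$, and let $f^\flat$ be its part with $|k|\le N$ and $0<|\ell|\le N$. The other modes with $\ell\ne0$ have $N|\ell|/n_k\le1$, so they contribute at most $CN^{-1}\|\nabla f\|_I$ to \eqref{dual1}. We may assume $f^\flat\ne0$. Define $\zeta$ by
\[
\hat\zeta=(1+N|\ell|/n_k)\,\hat f^\flat\big/\|f^\flat\|_{L^2X},\qquad\text{so that}\qquad \iint f\zeta=\|f^\flat\|_{L^2X}.
\]
Then $\|\zeta\|_I\le CN^{1/2}$ and $\|\zeta_x\|_I\le CN$. From now on hats include the unitary Fourier transform in time, with dual variable $\sigma$. By Cauchy-Schwarz, $J(\sigma,\ell)=\sum_j|\hat\zeta_j|$ satisfies
\begin{equation}\label{J}
\sum_\ell\int J^2\,d\sigma\le CN .
\end{equation}

Let $\chi$ be smooth, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$, and put $\chi_k=\chi(k/N)$. Let $G^j$ be the sequence of Lemma \ref{green} with $z=-\sigma/\ell$. Define $\varphi$ by
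\[
i\ell\,\hat\varphi_k=\sum_j i^{\,j-k}\hat\zeta_j\,\chi_kG^j_k .
\]
For a function with coefficients $i^{-k}g_k$, multiplication by $\sin x$ replaces $g_k$ by $(g_{k-1}+g_{k+1})/2$, and multiplication by $\cos x$ replaces it by $i(g_{k-1}-g_{k+1})/2$. Hence
\begin{equation}\label{adj}
\varphi_t+\Lambda(\sin x\,\varphi_y)=\zeta+r,
\end{equation}
where $\hat r_k$ is the sum over $j$ of $\frac12i^{\,j-k}\hat\zeta_j\lambda_k$ times
\[
(\chi_{k+1}-\chi_k)(G^j_{k+1}-G^j_{k-1})+(\chi_{k+1}-2\chi_k+\chi_{k-1})G^j_{k-1}.
\]
So $\hat r_k=0$ unless $N\le|k|\le2N$, and Lemma \ref{green} gives
\[
|\hat r_k|\le CJ/N,\qquad |\ell\hat\varphi_k|\le CJ\sqrt{n_k}\le CJN,\qquad |(\cos x\,\varphi_y)^{\wedge}_k|\le CJ .
\]
With \eqref{J}, these imply $\|r\|_I\le C$ and the bounds for $\varphi_y$ and $\cos x\,\varphi_y$. Next, $\cD\varphi=\zeta+r-\Delta^{-1}(\sin x\,\varphi_y)$, and the coefficients of the last term are at most $CJ/\sqrt{n_k}$. This gives both bounds for $\cD\varphi$.

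We may replace $\varphi$ and $r$ by their real parts. By \eqref{adj}, $\varphi\in H^1(\mathbb R;L^2)$ and $\frac12\frac d{dt}\langle\Lambda^{-1}\varphi,\varphi\rangle=\langle\Lambda^{-1}\varphi,\zeta+r\rangle$. The integral in time of the absolute value of the right side is at most $CN^2$. Indeed, by Plancherel and Cauchy-Schwarz in time it is bounded by
\[
C\sum_\ell\sum_k\|\hat\varphi_k\|_{L^2_\sigma}\|\hat\zeta_k+\hat r_k\|_{L^2_\sigma}
\le CN\sum_\ell\|J\|_{L^2_\sigma}\sum_k\|\hat\zeta_k+\hat r_k\|_{L^2_\sigma},
\]
and $\sum_\ell(\sum_k\|\hat\zeta_k+\hat r_k\|_{L^2_\sigma})^2\le CN$ by the argument that gave \eqref{J}. Thus $\sup\|\varphi\|\le CN$. Finally, \eqref{adj} gives
\[
\|f^\flat\|_{L^2X}=\Big[\int f\varphi\Big]_{\partial I}-\iint\varphi\,\cL f-\iint fr ,
\]
and $|\iint fr|\le CN^{-1}\|f_x\|_I$. This proves \eqref{dual1}. \qed

\section{Rapid decay on rectangular tori}\label{S4}

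Let $S$ be the projection onto the shear modes $(k,0)$ with $|k|\le\nu^{-1/4}$. These are the shear modes whose viscous decay rate is at most $\sqrt\nu$.

\begin{Theorem}\label{T2}
Let $\kappa>1$ and $\tau>0$. There are $c,C>0$ such that the following hold for $0<\nu\le c$ and data \eqref{data}.

{\rm(a)} If $\eps\le c\sqrt\nu$, then
\[
\|w_{\ne}(t)\|\le\|(1-S)\omega(t)\|\le Ce^{-c\sqrt\nu t}\|(1-S)\omega(0)\|,\qquad 0\le t\le\tau/\nu .
\]

{\rm(b)} If $\eps\le c$, then
\[
\int_0^{\tau/\nu}\|w_{\ne}\|^2\,dt\le C\Big(\frac1{\sqrt\nu}+\frac\eps\nu\Big)\eps^2 .
\]
\end{Theorem}

The right side in (a) includes the high shear modes of the data, which do not appear in the estimate of \cite{WZZ}. It is at most $C\eps e^{-c\sqrt\nu t}$, which is the form of the vorticity estimate in the threshold problem as posed in \cite{CJWZ}.

The bound on $\partial_x(u^xw)$ in \eqref{Fest} required $\eps\ll N^{-5/2}$. Most of this section is devoted to relaxing that to $\eps\ll N^{-2}$.

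Fix an initial time $t_1$ and an integer $N$ with $\nu\le N^{-4}$. Translate $x$ so that $\Omega(t_1)=\alpha_1\cos x$, and let $\alpha=\alpha_1e^{-\nu(t-t_1)}$. By Lemma \ref{energy}, $c\le\alpha\le C$. Use $\int_{t_1}^t\alpha$ as the new time, put $\mu=\nu/\alpha\le CN^{-4}$, and write
\[
\omega/\alpha=\cos x+\bw+v .
\]
Here $\bw(t,x)$ is a solution of $\bw_t=\mu(\Delta+1)\bw$ containing only modes with $2\le|k|\le N$, to be chosen below. Note that $Pv(0)=0$. In this section $u=\nabla^\perp\Delta^{-1}v$ and $\bar u=\partial_x\Delta^{-1}\bw$. Then
\begin{equation}\label{veq}
\cD v+\bar uv_y+u\cdot\nabla v=(\sin x-\bw_x)u^x+\mu(\Delta+1)v,
\end{equation}
and $\cL v=\cD v-\sin x\,u^x$. On an interval $I=[0,T]$ with $T\le CN^4$, define
\[
\eta=\sup\|v\|+N^{-2}\|\nabla v\|_I,\qquad \cX=\|v\|_{L^2(I;X)} .
\]

\begin{Proposition}\label{key}
If $\delta$ is small enough and
\begin{equation}\label{hyp}
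\eta+\sup\|\bw\|+N^{-2}\|\bw_x\|_I\le\delta N^{-2},
\end{equation}
then
\[
\cX\le CN\eta,\qquad \sup\|Pv\|\le C\delta\eta,\qquad \Big|\iint(\Lambda\bw)_xu^xv\Big|\le C\delta\eta^2 .
\]
\end{Proposition}

\begin{proof}[Proof of Theorem \ref{T2}]
(a) Take $N=\lfloor\nu^{-1/4}\rfloor$, so that $\mu\ge cN^{-4}$. Choose $\bw(0)$ so that $v(0)=(1-S)\omega(t_1)/\alpha_1$. By Lemma \ref{energy} and the energy estimate for $\bw$, the quantity $\|v(0)\|$ and the terms with $\bw$ in \eqref{hyp} are at most $C\eps$. Pairing \eqref{veq} with $\Lambda v$ gives
\[
\frac12\frac d{dt}\langle\Lambda v,v\rangle+\mu\langle-(\Delta+1)v,\Lambda v\rangle=-\int(\Lambda\bw)_xu^xv .
\]
The second term is at least $cN^{-4}\|\nabla(1-P)v\|^2$. As long as \eqref{hyp} holds, Proposition \ref{key} and $T\le CN^4$ therefore give $\eta^2\le C\|v(0)\|^2+C\delta\eta^2$. Fix $\delta$ small. If $\eps\le c\sqrt\nu$, continuity in $T$ shows that \eqref{hyp} and $\eta\le C\|v(0)\|$ hold up to the original time $\tau/\nu$. Moreover $\|(1-S)v\|_I\le\cX+N^{-1}\|\nabla v\|_I\le CN\eta$. In the original variables, $f(t)=\|(1-S)\omega(t)\|$ thus satisfies
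\[
f(t)\le Cf(t_1),\qquad \int_{t_1}^tf^2\le C\nu^{-1/2}f(t_1)^2\qquad(0\le t_1\le t\le\tau/\nu).
\]
Hence $(t-t_1)f(t)^2\le C\nu^{-1/2}f(t_1)^2$. So $f$ is halved on every interval of length $C\nu^{-1/2}$, and (a) follows.

(b) Take $\bw=0$ and $N=\lfloor(\sqrt\nu+K\eps)^{-1/2}\rfloor$ with $K$ a large constant. By Lemma \ref{energy}, $[0,\tau/\nu]$ can be divided into at most $C/(\nu N^4)$ intervals of length at most $N^4$, on each of which $\int\|\nabla w\|^2\le N^4\eps^2$. Let $t_1$ be the left endpoint of one of them. Since $(1-P)v=w/\alpha$, we have $\eta\le C\eps+C\sup\|Pv\|$ there. Proposition \ref{key} and continuity give $\eta\le C\eps$, and hence $\cX^2\le CN^2\eps^2$. The sum over the intervals is at most $C\eps^2/(\nu N^2)$, which proves (b).
\end{proof}

We now prove Proposition \ref{key}. Assume \eqref{hyp} with $\delta\le1$, and set
\[
\cZ=\|\cos x\,u^x\|_{L^2(I;L^\infty_xL^2_y)},\qquad \cY=\eta+N^{-1}\cX+\cZ .
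\]
By Bernstein's and Ladyzhenskaya's inequalities and Lemma \ref{vel},
\begin{equation}\label{basic}
\begin{gathered}
\|\bw_x\|\le\delta N^{-1},\qquad |\bw_x|\le C\delta N^{-1/2},\qquad |\bar u|+|u_0^y|\le C\delta N^{-2},\\
\|v^2\|_I\le CN^2\eta^2,\qquad \|u^y_{\ne}v\|_I\le CN\eta\cY,\\
\|((\bar u+u^y)v)_{\ne}\|_I+\|u^y_{\ne}\bw\|_I\le C\delta N^{-1}\cY .
\end{gathered}
\end{equation}

\subsection{The flux $u^xv$}

\begin{Lemma}\label{flux}
Let $\varphi$ be real, of class $H^1$ in time, and contain only modes with $|k|,|\ell|\le4N$. Put
\[
[\varphi]=N^{-3}\|\varphi_x\|_I+N^{-2}\|\varphi_y\|_I+N^{-1}\big(\|\cos x\,\varphi_y\|_I+\|\partial_x\cD\varphi\|_I+\sup\|\varphi\|\big).
\]
Then $|\iint\varphi_xu^xv|\le CN^3[\varphi]\,\eta\cY$.
\end{Lemma}

\begin{proof}
Normalize $[\varphi]=1$. Let $\cM$ be the Hardy-Littlewood maximal operator in $x$. Bernstein's inequality, \eqref{tri} and the maximal theorem bound each of
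\[
\|\varphi_{xy}\|_I,\quad \|\cM\varphi_x\|_{L^2_tL^2_xL^\infty_y},\quad \|\varphi_x\|_{L^\infty_{t,x,y}},\quad \|\varphi_y\|_{L^2_tL^\infty},\quad N^{-1}\|\varphi_x\|_{L^2_tL^\infty}
\]
by $CN^3$. Write $x_s=x-s\sin x$ and define
\[
p(t,x,y,r)=\int_0^r\big[\varphi(t,x_s,y)-\varphi(t,x,y)\big]\,ds .
\]
Since $p_r=-\sin x\int_0^r\varphi_x(x_s)\,ds$, we have
\[
p_x+\sin x\,p_r=q-r\varphi_x,\qquad q=\cos x\int_0^r(\cos x-s)\varphi_x(x_s)\,ds .
\]
Below, derivatives of $p$ are taken at fixed $r$, and then $p$, its derivatives and $q$ are evaluated at $r=v$. The chain rule and \eqref{veq} give
\[
\iint\varphi_xu^xv=-\Big[\int p\Big]_{\partial I}+\iint\Big(\cD p+(\bar u+u^y)p_y+u^xq-\bw_xu^xp_r+\mu p_r(\Delta+1)v\Big).
\]
We bound the terms in turn, using \eqref{basic}, $N^2\eta\le1$, and $|\int_0^r|g(x_s)|\,ds|\le C|r|\cM g(x)$.

\emph{The boundary term.} Since $|p|\le v^2\|\varphi_x\|_{L^\infty}$, it is at most $CN^3\eta^2$.

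\emph{The term $\cD p$.} We have
\[
\cD p=\int_0^v\big[(\cD\varphi)(x_s)-(\cD\varphi)(x)+(\sin x-\sin x_s)\varphi_y(x_s)\big]ds
\]
and $|\sin x-\sin x_s|\le|s||\cos x_s|+s^2$. Hence
\[
|\cD p|\le Cv^2\big(\cM(\partial_x\cD\varphi)+\cM(\cos x\,\varphi_y)\big)+C|v|^3\|\varphi_y\|_{L^\infty}.
\]
The integral is at most $C(N+N^3\eta)\|v^2\|_I\le CN^3\eta^2$.

\emph{The term with $p_y$.} For $\bar u+u_0^y$ use $|p_y|\le Cv^2\cM\varphi_{xy}$, which gives $CN^{-2}N^3\|v^2\|_I\le CN^3\eta^2$. For $u^y_{\ne}$ use $|p_y|\le C|v|\cM\varphi_y$, which gives $CN^2\|u^y_{\ne}v\|_I\le CN^3\eta\cY$.

\emph{The term $u^xq$.} Here $|q|\le C|\cos x|(|v|+v^2)\cM\varphi_x$. By \eqref{tri} and $\|u^x\|_{\infty,2}\le C\eta$, the integral is at most $CN^3(\cZ\eta+\eta\|v^2\|_I)\le CN^3\eta\cY$.

\emph{The term with $\bw_x$.} Here $|p_r|\le C|v|\cM\varphi_x$. By \eqref{tri} and Lemma \ref{vel} we get $CN^{-1/2}\cdot N^{-1/2}\cX\cdot\eta N^3\le CN^3\eta\cY$.

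\emph{The viscous term.} It equals $-\iint\mu(p_{rx}v_x+p_{ry}v_y+p_{rr}|\nabla v|^2-p_rv)$. We have
\[
|p_{rr}|\le\|\varphi_x\|_{L^\infty},\qquad |p_r|\le|v|\|\varphi_x\|_{L^\infty},\qquad |p_{rx}|+|p_{ry}|\le CN|v|\|\varphi_x\|_{L^\infty}.
\]
So it is at most $CN^{-4}(N^3\|\nabla v\|_I^2+N^5\eta\|\nabla v\|_I)\le CN^3\eta^2$.
\end{proof}

\subsection{The norm $\cX$}
Let $\varphi$ be given by Proposition \ref{dual} for $f=v$. To remove the main effect of $\bw$, we test \eqref{veq} against $\tilde\varphi=(1+\vartheta)\varphi$, where $\vartheta=\bw_x\sin x$. We have $|\vartheta|\le C\delta N^{-1/2}$ and $|\vartheta_t|\le C\delta N^{-5/2}$, and an $x$-derivative costs a factor $CN$. Thus $[\tilde\varphi]\le C$ by \eqref{dual2}. The result of testing is
\begin{align*}
\iint\varphi\,\cL v={}&-\iint\vartheta\varphi\,\cD v-\iint\varphi u^x(\bw_x\cos^2x+\bw_x^2\sin x)\\
&+\iint\Big(\mu\tilde\varphi(\Delta+1)v+\tilde\varphi_xu^xv+\tilde\varphi_y(\bar u+u^y)v\Big).
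\end{align*}
In the first integral we move $\cD$ onto $\vartheta\varphi$, which has zero average in $y$, and obtain $CN\eta+C\delta\cX$. By \eqref{basic} and Lemma \ref{vel}, the second is at most
\[
CN^2\big(\delta N^{-1}\cZ+\delta N^{-3/2}N^{-1/2}\cX\big)\le C\delta N\cY .
\]
The three terms in the last integral are at most $CN^{-4}N^3\|\nabla v\|_I\le CN\eta$, then $CN^3\eta\cY\le C\delta N\cY$ by Lemma \ref{flux}, and $C\delta N\cY$ by \eqref{basic}. So \eqref{dual1} gives
\begin{equation}\label{Xest}
N^{-1}\cX\le C\eta+C\delta\cY .
\end{equation}

\subsection{The norm $\cZ$}

\begin{Lemma}\label{mor}
We have $\cZ^2\le C\eta^2+C\delta\cY^2$.
\end{Lemma}

\begin{proof}
For $\ell\ne0$, let $h_k$ denote the Fourier coefficients of $\Lambda v$, and note that $\lambda_k\ge c$ because $\kappa>1$. Put $a_k=|\ell|/n_k$. Define the bounded odd sequence $M_k$ by $M_0=0$ and $M_{k+1}-M_k=(a_k+a_{k+1})/2$. The formula
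\[
(\Gamma v)^\wedge_k=\ell^{-1}\lambda_k\big[(M_k+\tfrac12a_k)h_{k+1}+(M_k-\tfrac12a_k)h_{k-1}\big],
\]
with $\Gamma=0$ on shear modes, defines a real symmetric operator that is bounded on $L^2$ and on $H^1$. The coefficients of $-\sin x\,\partial_y\Lambda v$ are $\frac\ell2(h_{k+1}-h_{k-1})$. Expanding and shifting indices, we find
\[
\frac d{dt}\langle\Gamma v,v\rangle=-\mathcal G+2\langle\Gamma v,\cL v\rangle,\qquad
\mathcal G=\sum_{\ell\ne0}\sum_k\Big(\tfrac12\lambda_ka_k|h_{k+1}+h_{k-1}|^2+V_k|h_k|^2\Big).
\]
Here, with $s_k=\lambda_{k+1}-\lambda_k=(2k+1)/(n_kn_{k+1})$,
\begin{align*}
V_k&=\lambda_{k+1}(M_{k+1}-a_{k+1})-\lambda_{k-1}(M_{k-1}+a_{k-1})\\
&=M_k(s_k+s_{k-1})+\tfrac12|\ell|(\lambda_{k+1}s_k-\lambda_{k-1}s_{k-1}).
\end{align*}
This sequence is even, and $V_0=|\ell|\lambda_1s_0$. For $k\ge1$ we have $M_k\ge ka_k$ and $\lambda_{k-1}\le\lambda_{k+1}\le1$, so
\[
V_k\ge|\ell|\lambda_{k-1}\Big[\frac k{n_k}(s_k+s_{k-1})+\frac{s_k-s_{k-1}}2\Big]=\frac{|\ell|\lambda_{k-1}(n_k+1)}{n_{k-1}n_kn_{k+1}} .
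\]
Thus $V_k\ge ca_k/n_k$ for all $k$. The coefficients of $\cos x\,u^x$ are at most $Ca_k(|h_{k+1}+h_{k-1}|+n_k^{-1/2}|h_{k-1}|)$. Since $\sum_ka_k\le C$, it follows that $\cZ^2\le C\int_I\mathcal G$.

It remains to bound $\iint\Gamma v\,\cL v$. By \eqref{veq},
\[
\cL v=\mu(\Delta+1)v-\partial_x\big(u^x(v+\bw)\big)-\partial_y\big((\bar u+u^y)v+u^y\bw\big).
\]
The viscous term gives $C\eta^2$. Since $\|\partial_y\Gamma v\|\le C\|v_{\ne}\|$, the last term gives $C\cX\delta N^{-1}\cY\le C\delta\cY^2$ by \eqref{basic}.

For the middle term, write $\Gamma=\cos x\,\Gamma_1+\Gamma_2$, where $\Gamma_1$ is the Fourier multiplier $2\ell^{-1}\lambda_k^2M_k$. The coefficients of $\Gamma_2v$ are at most $C|\ell|^{-1}n_k^{-1/2}(|h_{k+1}|+|h_{k-1}|)$. Hence $\partial_x\Gamma v=\cos x\,g_1+g_2$, where the norms of $g_1$ and $g_2$ in $L^2_xL^\infty_y$ are at most $C\|\nabla v\|$ and $C\|v_{\ne}\|$. By \eqref{tri} and Lemma \ref{vel}, this term gives $C\delta N^{-2}(\|\nabla v\|_I\cZ+\cX^2)\le C\delta\cY^2$. Since $|\langle\Gamma v,v\rangle|\le C\eta^2$, the lemma follows.
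\end{proof}

\subsection{Proof of Proposition \ref{key}}
For $\delta$ small, \eqref{Xest} and Lemma \ref{mor} give $\cY\le C\eta$, and so $\cX\le CN\eta$. For $e=\cos x$ or $\sin x$, equation \eqref{veq} gives $\frac d{dt}\int ev=\int e_xu^xv_{\ne}$. Therefore $\sup\|Pv\|\le C\cX^2\le C\delta\eta$. Finally, \eqref{hyp} and the equation for $\bw$ give $[\Lambda\bw]\le C\delta N^{-3}$. Lemma \ref{flux} with $\varphi=\Lambda\bw$ yields the last assertion. \qed

\section{Optimality}\label{S5}

We now show that both terms in $T_*$ are necessary. The first comes from the extrema of the shear. The second comes from the closed streamlines created by the mode $b\cos y$.

\begin{Theorem}\label{T3}
Let $\nu$ and $d_0$ be positive and sufficiently small.

{\rm(a)} For every $\kappa\ge1$ there are data \eqref{data} with $b=0$, $w(0)=w_{\ne}(0)$ and $\eps>0$ arbitrarily small, such that $\|w_{\ne}(t)\|\ge\eps/4$ for $0\le t\le c\nu^{-1/2}$.

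{\rm(b)} For $\kappa=1$ there are data with $\eps>0$ and $d\le d_0$ such that $\|w_{\ne}(t)\|\ge\eps/4$ for $0\le t\le c(\nu^{-1/2}+d_0/\nu)$.
\end{Theorem}

\begin{proof}
Take $w(0)$ to be a small multiple of a smooth function $g$ orthogonal to $1$ and to $\ker\Lambda$. Solutions depend differentiably on their data. So it suffices to prove $\|f_{\ne}(t)\|\ge\|g\|/2$ on the stated time interval for the solution of
\[
f_t=\nu\Delta f+e^{-\nu t}(1-P)\{\cos x+b\cos y,\Lambda f\},\qquad f(0)=g .
\]
As in Lemma \ref{energy}, $\|f\|\le C\|g\|$, and one can take $C=\sqrt2$ when $\kappa=1$.

(a) Let $\ell=2\kappa$ and $g=\Delta[\chi(\nu^{-1/4}(x-\pi/2))e^{i\ell y}]$, with $\chi$ a fixed bump function. Then
\[
\|\nu\Delta g\|+\|(\sin x-1)g\|+\|\Delta^{-1}g\|\le C\sqrt\nu\|g\|,
\]
and so $\|\Lambda(\sin x\,g)-g\|\le C\sqrt\nu\|g\|$. It follows that
\[
\Big|\frac d{dt}\langle f,g\rangle+i\ell e^{-\nu t}\langle f,g\rangle\Big|\le C\sqrt\nu\|g\|^2 .
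\]
Hence $\|f\|\ge(1-C\sqrt\nu t)\|g\|$. Taking real parts proves (a).

(b) By (a) we may assume $d_0\ge\sqrt\nu$. Let $b=d_0/2$. For a small constant $r>0$ put
\[
\Psi=\frac{1+b-\cos x-b\cos y}{br^2},\qquad g=\Phi(\Psi).
\]
We choose $\Phi\ne0$ in a fixed four-dimensional subspace of $C_c^\infty(0,1)$ so that $g$ is orthogonal to $1$, $\cos x$ and $\cos y$. By parity it is also orthogonal to $\sin x$ and $\sin y$. On $\{\Psi<1\}$ we have $|y|\le Cr$ and $|\nabla\Psi|^2+|\Delta\Psi|\le C/(br^2)$. The area of $\{\Psi<s\}$ has derivative comparable to $r^2\sqrt b$ for $0<s<1$. Equivalence of norms on the subspace gives $\|\Delta g\|\le C\|g\|/(br^2)$, and Cauchy-Schwarz in $y$ gives $\|g_0\|^2\le Cr\|g\|^2$. Fix $r$ so that $\|g_0\|\le\|g\|/4$.

Since $g$ is a function of $\cos x+b\cos y$, we have $\frac d{dt}\langle f,g\rangle=\nu\langle f,\Delta g\rangle$. Thus, for $t\le cb/\nu$,
\[
\tfrac9{10}\|g\|^2\le\langle f,g\rangle\le\|f_{\ne}\|\|g\|+\tfrac{\sqrt2}4\|g\|^2 ,
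\]
which gives $\|f_{\ne}\|\ge\|g\|/2$.
\end{proof}

\section{Discussion}\label{S6}

Theorems \ref{T1} and \ref{T3} determine the worst-case relaxation time on the square torus, up to constants, for all small $\nu$ and $d$. Theorem \ref{T2} shows that on rectangular tori the optimal linear rate persists for $L^2$ perturbations of size $c\sqrt\nu$. Three questions are not settled here.

First, the decay in Theorem \ref{T1} is in time average, and we do not claim that the exponent $5/7$ is optimal. Exponential decay of $w_{\ne}$ at an enhanced rate is ruled out by \cite{CEW}. One may still hope that $\|w_{\ne}(t)\|\ll\eps$ at every time $t\gg T_*$. To prove this one would have to control the transfer of enstrophy from the shear modes back to $w_{\ne}$ in the presence of the $y$-bar mode.

Second, our lower bound is sharp in terms of $d$, but it uses data with $b$ comparable to $d$. We do not know whether the exponent $4/5$ can be improved when $b=0$. For $L^2$ balls of radius $\nu^\gamma$ on the square torus, our results show that the time scale $\nu^{-1/2}$ holds when $\gamma\ge5/8$ and fails when $\gamma<1/2$.

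Third, we have not proved that the size $\sqrt\nu$ in Theorem \ref{T2}(a) is optimal. Heuristically it is. A coherent vortex pair of radius $r$ at an extremum of the shear has $L^2$ norm of order $r^2$, and it should survive for a time $r^2/\nu$. This is the time $\eps/\nu$ in Theorem \ref{T2}(b).

\end{document}
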